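\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\divi}{div}
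\begin{document}
\title{Modular heights of K-semistable integral models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Odaka's conjecture that an integral model of a Fano variety over a number field minimizes the modular height when all its reductions are K-semistable Fano varieties. The analogous statement holds for Calabi--Yau and canonically polarized varieties. There is no restriction on the dimension or on the residue characteristics. The proof rests on inversion of adjunction for log canonical fibers in positive and mixed characteristic, which we obtain by using Wronskians to specialize valuations.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper compares the modular heights of the integral models of a polarized variety. Our method is to pass from a divisor over a model to a divisor over one of its closed fibers, while keeping control of the log discrepancy. It shows that models with K-semistable reductions have the least height, whenever the canonical class is proportional to the polarization. It also proves inversion of adjunction over a discrete valuation ring of positive residue characteristic.

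\subsection{Minimal modular heights}\label{height introduction}

Let $X$ be a geometrically integral normal projective variety of dimension $n\ge1$ over a number field $F$. Let $L$ be an ample $\Q$-line bundle, put $V=(L^n)$, and assume
\begin{equation*}
 K_X\sim_\Q\lambda L,\qquad \lambda\in\Q.
\end{equation*}
A \emph{model} over a finite extension $F'/F$ is a normal projective flat $\OO_{F'}$-scheme $\XX$ with a relatively ample $\Q$-line bundle $\LL$, together with an identification of its generic fiber with $(X,L)_{F'}$.

Suppose that $X$ is smooth, and give $L$ smooth metrics $h$ of positive curvature at the archimedean places. Their volume forms metrize $K_X$. Odaka \cite{Od2} generalized the Faltings height of an abelian variety by the \emph{modular height}
\begin{equation}\label{modular height}
 h_K(\XX,\LL,h)=\frac1{[F':\Q]\,V}\left(\overline K_{\XX/\OO_{F'}}\cdot\overline\LL^n-\frac{n\lambda}{n+1}\,\overline\LL^{n+1}\right).
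\end{equation}
The normalizations in the literature differ by a positive factor and a term independent of the model. For two models with the same metrics, the difference of the heights is a finite sum of local intersection numbers; see \eqref{global difference}. When $X$ is singular, we use that sum to compare heights.

We call a model over $F$ \emph{globally K-semistable} if $K_{\XX/\OO_F}\sim_\Q\lambda\LL$ and every geometric closed fiber is a normal K-semistable polarized variety. K-semistability has its original meaning: every normal ample test configuration has nonnegative Donaldson--Futaki invariant.

\begin{theorem}\label{height theorem}
Let $(\XX,\LL)$ be a globally K-semistable model of $(X,L)$. For every model $(\XX',\LL')$ over a finite extension of $F$, and any common choice of metrics,
\begin{equation*}
 h_K(\XX',\LL',h)\ge h_K(\XX,\LL,h).
\end{equation*}
\end{theorem}

For smooth $X$, the \emph{intrinsic modular height} is the infimum of \eqref{modular height} over all finite extensions, models and metrics. The theorem removes the infimum over models.

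\begin{corollary}
If $X$ is smooth and has a globally K-semistable model, then its intrinsic modular height is the infimum over the metrics on the base changes of that model. Any two globally K-semistable models have the same height for the same metrics.
\end{corollary}

For $L=-K_X$, Theorem~\ref{height theorem} is Odaka's minimization conjecture in the form recalled by Andreasson--Berman \cite[Introduction]{AB}. They use it to relate their conjectural bound for heights of arithmetic Fano varieties to the intrinsic modular height. The closest earlier result is due to Hattori--Odaka \cite{HO}, who prove the minimization property for several classes of polarized varieties under stronger hypotheses on the reductions. The analogous problem over a complex curve is the minimization of the CM degree. It was solved by Wang--Xu \cite{WX} for canonically polarized varieties and by Blum--Xu \cite{BX} for Fano varieties; see \cite{Hat} for further cases.

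Odaka's conjecture can be stated for an arbitrary polarization. We treat only the three cases in which $K_X$ is proportional to $L$, and we make no assertion about the existence of globally K-semistable models.

\subsection{Inversion of adjunction}\label{adjunction introduction}

Our second theorem is local. Let $\OO$ be a complete discrete valuation ring whose residue field $k$ is algebraically closed of characteristic $p>0$. Its fraction field may have characteristic $0$ or $p$. By an \emph{$\OO$-variety} we mean a normal integral separated flat $\OO$-scheme of finite type, whose generic fiber is geometrically normal and geometrically integral of dimension $n\ge1$.

Let $\XX$ be an $\OO$-variety with reduced special fiber $X_0$. Let $\Delta$ be an effective $\Q$-divisor containing no component of $X_0$, such that $K_{\XX/\OO}+\Delta$ is $\Q$-Cartier. On the normalization $X_0^\nu$, adjunction defines the different $\Delta_0$, with
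\begin{equation*}
 K_{X_0^\nu}+\Delta_0=(K_{\XX/\OO}+\Delta)|_{X_0^\nu}.
\end{equation*}

\begin{theorem}\label{adjunction theorem}
If $(X_0^\nu,\Delta_0)$ is log canonical, then $(\XX,X_0+\Delta)$ is log canonical at every point of $X_0$. The same holds after every finite extension of $\OO$.
\end{theorem}

For varieties in characteristic zero, inversion of adjunction for log canonicity is a theorem of Kawakita \cite{Kaw}, whose proof uses resolution of singularities and vanishing theorems. In positive characteristic, the known cases include smooth ambient varieties \cite{Zhu} and families of surfaces for $p>5$ \cite{Pat}. There are also versions for singularities defined by Frobenius \cite{Sch} or by big Cohen--Macaulay algebras \cite{MSTWW}. These impose stronger conditions on the fiber. For example, the cone over a supersingular plane cubic is log canonical but not $F$-pure. The proof of Theorem~\ref{adjunction theorem} uses no vanishing theorem, and it uses resolution only in dimension two.

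\subsection{Outline of the proof and organization}

Let $\eta$ be an $r$-canonical form on a variety over $k$. The log discrepancy which it defines at a divisorial valuation $w$ is
\begin{equation}\label{Kahler formula}
 \frac1r\sup_{f_1,\ldots,f_n}w\left(\frac{\eta}{(\dlog f_1\wedge\cdots\wedge\dlog f_n)^r}\right).
\end{equation}
This expression makes sense for every real valuation, and it is a form of Temkin's K\"ahler seminorm \cite{Tem}. Thus an upper bound for the log discrepancy is a family of inequalities for Jacobians, and these inequalities can be reduced modulo a uniformizer.

In Section~\ref{adjunction section}, we carry out this reduction. A valuation on $\XX$ induces only a seminorm on $X_0$. In characteristic $p$, Jacobians do not control the associated spectral seminorm, but Wronskians of large order do. We then extract a real valuation satisfying the same inequalities. Finally, we use a $p$-basis to show that \eqref{Kahler formula} cannot be negative at any real valuation on a log canonical pair.

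In Section~\ref{stability section}, we prove that a K-semistable variety over $k$ satisfies the valuative inequality found by Fujita \cite{Fuj} and Li \cite{Li1} in characteristic zero. We approximate the filtration of a divisor by test configurations which are stable under finitely many higher derivations. This controls the discrepancies of the unwanted components. The problem of controlling discrepancies in such approximations was raised by Li \cite{Li2}; see also Trusiani \cite{Tru} over the complex numbers.

In Section~\ref{comparison section}, we combine these results by means of divisors of basis type, as in the geometric arguments of \cite{BX,Hat}, and deduce both theorems.

\section{Specialization of valuations}\label{adjunction section}

This section proves the essential case of Theorem~\ref{adjunction theorem}, that of a vertical divisor of multiplicity one. Proposition~\ref{specialization} produces a real valuation on the special fiber, and Proposition~\ref{real to divisorial} replaces it by a divisor.

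\subsection{Notation and normalizations}\label{notation}

We keep the data $\OO,\XX,\Delta$ of Section~\ref{adjunction introduction}, and let $\pi$ be a uniformizer. The morphism $\XX\to\Spec\OO$ is smooth outside a subset of codimension at least two. For a finite extension $\OO'/\OO$, the scheme $\XX_{\OO'}$ has normal generic fiber and reduced special fiber. It is therefore normal, and it satisfies the same hypotheses, with the same pair $(X_0^\nu,\Delta_0)$.

Fix $r\ge1$ such that $r(K_{\XX/\OO}+\Delta)$ is Cartier. We write $\eta$ for a local generator of the corresponding line bundle, viewed as a rational relative $r$-canonical form. Its restriction $\eta_0$ to the generic points of $X_0$ has divisor $-r\Delta_0$ on $X_0^\nu$. Hence $(X_0^\nu,\Delta_0)$ is log canonical exactly when each $\eta_0$ has a pole of order at most $r$ along every divisor centered in its chart.

Let $E$ be a prime divisor on an $\OO$-variety $\YY$ birational to $\XX$, and suppose that $E$ has a center on $\XX$. We take $\eta$ near that center and regard it as a section of $\omega_{\YY/\OO}^{r}$ at the generic point of $E$. The log discrepancy of $(\XX,X_0+\Delta)$ is
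\begin{equation}\label{log discrepancy}
 a(E)=\frac1r\ord_E(\eta)+1-\ord_E(\pi).
\end{equation}

By the reduced fiber theorem \cite{BLR}, there is a finite extension $\OO'/\OO$, say of degree $e$, such that the normalization $\YY'$ of $\YY_{\OO'}$ has reduced special fiber.

\begin{lemma}\label{base change}
Suppose that $b=\ord_E(\pi)>0$. Every divisor $E'\subset\YY'$ above $E$ satisfies $\ord_{E'}(\eta)\le(e/b)\ord_E(\eta)$, and at least one satisfies $a(E')\le(e/b)\,a(E)$.
\end{lemma}
\begin{proof}
Let $B$ be the local ring of $\YY$ at $E$, with uniformizer $y$. The ring $B\otimes_\OO\OO'$ is Gorenstein. If $\mathfrak c$ is the conductor of its normalization, duality gives
\begin{equation*}
 \ord_{E'}(\eta)=(e/b)\ord_E(\eta)-r\ord_{E'}(\mathfrak c).
\end{equation*}
This proves the first assertion. Let $\pi'$ be a uniformizer of $\OO'$. The element $\pi'^{\,e-1}/y$ does not lie in $B\otimes\OO'=\bigoplus_{i<e}B\pi'^{\,i}$, so it does not lie in $\mathfrak c$. Thus $\ord_{E'}(\mathfrak c)\ge e-e/b$ for some $E'$. The second assertion follows from \eqref{log discrepancy}.
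\end{proof}

\subsection{Wronskians}

On a smooth scheme of relative dimension $n$ over any base, the sheaf of principal parts of order $d$ has a filtration with quotients $\operatorname{Sym}^j\Omega$, for $0\le j\le d$. Its rank is $N_d$ and its determinant is $\omega^{m_d}$, where
\begin{equation*}
 N_d=\binom{n+d}{n},\qquad m_d=\binom{n+d}{n+1}=\frac{dN_d}{n+1}.
\end{equation*}
The exterior product of the jets of $N_d$ functions is therefore a section of $\omega^{m_d}$. In \'etale coordinates $z$, with divided power derivatives $\partial^{[\alpha]}$, it is
\begin{equation*}
 \Wr_d(f_1,\ldots,f_{N_d})=\det\bigl(\partial^{[\alpha]}f_i\bigr)_{|\alpha|\le d,\ i}\,(dz_1\wedge\cdots\wedge dz_n)^{m_d}.
\end{equation*}
This construction is multilinear over the base and commutes with base change. Multiplying all the functions by $g$ multiplies it by $g^{N_d}$. In order one,
\begin{equation}\label{first Wronskian}
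 \Wr_1(t_0,\ldots,t_n)=t_0\cdots t_n\,\dlog(t_1/t_0)\wedge\cdots\wedge\dlog(t_n/t_0).
\end{equation}

\begin{lemma}\label{Veronese}
The $N_d$ monomials of degree $d$ in $t=(t_0,\ldots,t_n)$ satisfy
\begin{equation*}
 \Wr_d\bigl((t^\alpha)_{|\alpha|=d}\bigr)=\pm\Wr_1(t)^{m_d}.
\end{equation*}
\end{lemma}
\begin{proof}
This is a universal identity in the jets of the $t_i$. By homogeneity, we may take $t_0=1$. At a point $x$, replace the monomials of degree at most $d$ in the $t_i$ by those in the $t_i-t_i(x)$. This change is unipotent. The matrix of jets is now block triangular, and its diagonal blocks are the symmetric powers of the Jacobian matrix.
\end{proof}

\subsection{A valuation on the special fiber}

For an $n$-tuple $f$ of nonzero rational functions, we write $\dlog f=\dlog f_1\wedge\cdots\wedge\dlog f_n$. A \emph{real valuation} on a function field over $k$ takes real values on nonzero elements and is trivial on $k$.

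\begin{proposition}\label{specialization}
Let $E$ be a divisor over $\XX$ with $\ord_E(\pi)=1$. Let $\Spec R$ be an affine neighborhood of its center on which $\eta$ is a generator, and let $Z$ be a component of $\Spec R/\pi R$ through that center. There is a real valuation $w$ on $k(Z)$, nonnegative on $\OO(Z)$, such that
\begin{equation}\label{specialized inequality}
 w\bigl((\dlog f)^r/\eta_0\bigr)\ge-r\,a(E)\qquad\text{for all }f\in(k(Z)^\times)^n.
\end{equation}
\end{proposition}
\begin{proof}
We pass from $\ord_E$ to a quotient seminorm, then to its spectral seminorm, and then to a multiplicative seminorm. Put $a=a(E)$ and $R_0=R/\pi R$. For $f\in R_0$, define
\begin{equation*}
 \|f\|=\inf\bigl\{\exp(-\ord_E\tilde f):\tilde f\in R\text{ lifts }f\bigr\},\qquad
 \rho(f)=\lim_{j\to\infty}\|f^j\|^{1/j}.
\end{equation*}
Both are ultrametric and submultiplicative. They are bounded by $1$ and take the value $1$ at $1$. Moreover, $\rho(f^j)=\rho(f)^j$.

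\smallskip
\noindent\textbf{Step 1.} Let $f_1,\ldots,f_{N_d}\in R$. Their Wronskian is regular on the smooth locus. Since $R$ is normal and $\Delta$ is effective, the function $\Wr_d(f)^r/\eta^{m_d}$ belongs to $R$. Its reduction is the corresponding expression on $X_0$, as one checks at the generic points of the reduced ring $R_0$. In particular, we obtain a map
\begin{equation*}
 W:R_0^{n+1}\longrightarrow R_0,\qquad W(t)=\Wr_1(t)^r/\eta_0,\qquad W(gt)=g^{r(n+1)}W(t).
\end{equation*}

The model containing $E$ is smooth over $\OO$ at the generic point of $E$, and each nonzero $f_i$ is a unit there times a power of $\pi$. Since $\ord_E(\eta)=ra$, multilinearity gives
\begin{equation*}
 \ord_E\bigl(\Wr_d(f)^r/\eta^{m_d}\bigr)\ge r\sum_i\ord_E(f_i)-rm_da.
\end{equation*}
We apply this to arbitrary lifts of the monomials $t^\alpha$, chosen independently of one another. By Lemma~\ref{Veronese},
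\begin{equation*}
 \|W(t)^{m_d}\|\le\exp(rm_da)\prod_{|\alpha|=d}\|t^\alpha\|^r.
\end{equation*}
Given numbers $\rho_i>\rho(t_i)$, there is a constant $C$ such that $\|t^\alpha\|\le C\prod_i\rho_i^{\alpha_i}$ for all $\alpha$. We have $\sum_{|\alpha|=d}\alpha_i=m_d$ and $N_d/m_d\to0$. Taking $m_d$-th roots and letting $d\to\infty$, we obtain
\begin{equation}\label{spectral inequality}
 \rho(W(t))\le\exp(ra)\prod_{i=0}^n\rho(t_i)^r\qquad(t\in R_0^{n+1}).
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We claim that $\rho(g)>0$ if $g\in R_0$ is nonzero on $Z$. Let $\mathfrak q$ be the center of $E$. The ring $R_{\mathfrak q}$ is excellent and normal, hence analytically irreducible. The Izumi--Rees theorem \cite{HS} gives $\ord_E\le C\ord_{\mathfrak q}$ on this ring, where $\ord_{\mathfrak q}$ is the adic order. Choose a valuation $u$ with integer values which dominates $\OO_{Z,\mathfrak q}$. Every lift of $g^j$ has $\mathfrak q$-adic order at most $ju(g)$. Thus $\rho(g)\ge\exp(-Cu(g))$.

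We now fix $z_1,\ldots,z_n,g_0\in R_0$ such that $\Spec R_0[1/g_0]$ is a nonempty open subset of $Z$ with \'etale coordinates $z$, on which $W(1,z)$ is invertible. Then $\rho(g_0)>0$.

\smallskip
\noindent\textbf{Step 3.} We use the smoothing procedure of \cite[Section~1.3.2]{BGR} and the minimal seminorm argument of \cite[Section~1.2]{Ber}. For a power-multiplicative seminorm $\sigma$ and an element $g$ with $\sigma(g)>0$, put
\begin{equation*}
 \sigma_g(f)=\lim_{j\to\infty}\sigma(g^jf)/\sigma(g)^j.
\end{equation*}
The sequence is nonincreasing. Its limit is a power-multiplicative seminorm, and $\sigma_g(gf)=\sigma(g)\sigma_g(f)$. If $\sigma$ satisfies \eqref{spectral inequality}, then so does $\sigma_g$: apply the inequality to $g^jt$ and use the homogeneity of $W$.

Consider the ultrametric power-multiplicative ring seminorms $\sigma\le\rho$ with $\sigma(1)=1$ which satisfy \eqref{spectral inequality} and
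\begin{equation*}
 \sigma(g_0f)=\rho(g_0)\sigma(f)\qquad(f\in R_0).
\end{equation*}
This set contains $\rho_{g_0}$. It is stable under infima of chains and under the operations $\sigma\mapsto\sigma_g$. By Zorn's lemma it has a minimal element $\sigma$. Then $\sigma_g=\sigma$ whenever $\sigma(g)>0$, so $\sigma$ is multiplicative.

Extend $\sigma$ to $R_0[1/g_0]$, and let $\mathfrak p$ be its kernel. For $f\in R_0$,
\begin{equation*}
 (\partial f/\partial z_i)^r=W(1,z_1,\ldots,z_{i-1},f,z_{i+1},\ldots,z_n)/W(1,z).
\end{equation*}
By \eqref{spectral inequality}, the derivations $\partial/\partial z_i$ preserve $\mathfrak p$. They induce $n$ independent $k$-derivations of its residue field. Since $k$ is perfect, this field has transcendence degree $n$, and $\mathfrak p=0$. Thus $w=-\log\sigma$ is a real valuation on $k(Z)$. Writing the $f_i$ with a common denominator, we deduce \eqref{specialized inequality} from \eqref{first Wronskian} and \eqref{spectral inequality}.
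\end{proof}

\subsection{From real valuations to divisors}

The valuation just constructed need not be divisorial. With a log resolution, one could retract it to a monomial valuation. The next proposition avoids resolution. For a different use of Frobenius to study log discrepancies of real valuations, see Canton \cite{Can}.

\begin{proposition}\label{real to divisorial}
Let $Z$ be an integral affine variety of dimension $n$ over $k$, and let $\eta_0$ be a nonzero rational $r$-canonical form. Suppose that a real valuation $w$, nonnegative on $\OO(Z)$, satisfies
\begin{equation*}
 b:=\inf_f w\bigl((\dlog f)^r/\eta_0\bigr)>0.
\end{equation*}
Then $\eta_0$ has a pole of order greater than $r$ along some divisor centered on $Z$.
\end{proposition}
\begin{proof}
We choose coordinates which almost attain the infimum and estimate the radius of convergence of the Taylor expansion in these coordinates. This gives a smooth family mapping to $Z$, on which $\eta_0$ has a pole. Put $K=k(Z)$, and fix $\epsilon>0$ with $2rn^2p\epsilon<b$.

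\smallskip
\noindent\textbf{Step 1.} Choose $t=(t_1,\ldots,t_n)$ with $w((\dlog t)^r/\eta_0)<b+r\epsilon$. Then $\dlog t\ne0$, so $t$ is a separating transcendence basis and a $p$-basis of $K$. Let $\vartheta_i=t_i\,\partial/\partial t_i$. Replacing $t_i$ by $f$ multiplies $\dlog t$ by $\vartheta_if/f$. The definition of $b$ therefore gives
\begin{equation*}
 w(\vartheta_if)\ge w(f)-\epsilon\qquad(f\in K).
\end{equation*}
For a power $q$ of $p$, consider the decomposition
\begin{equation*}
 K=\bigoplus_{0\le\beta_i<q}K^qt^\beta.
\end{equation*}
We claim that its projectors lower $w$ by at most $n(q-1)\epsilon$. For $q=p$, they are $\prod_i(1-(\vartheta_i-\beta_i)^{p-1})$, which proves the claim in this case. To pass from $q$ to $pq$, we apply this case to $g$ in each term $g^qt^\beta$. The additional loss is at most $qn(p-1)\epsilon$, as required.

Let $\tau:K\to K[[y_1,\ldots,y_n]]$ be the Taylor homomorphism with $\tau(t_i)=t_i(1+y_i)$ and $\tau\equiv\mathrm{id}$ modulo $y$. Write $\tau(f)=\sum_\alpha\tau_\alpha(f)y^\alpha$. If $q>\max_i\alpha_i$, then $\tau_\alpha$ is $K^q$-linear and multiplies $t^\beta$ by the integer $\binom\beta\alpha$. For $\alpha\ne0$ we can take $q\le p|\alpha|$. Hence
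\begin{equation}\label{Taylor bound}
 w(\tau_\alpha f)\ge w(f)-np\epsilon|\alpha|.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} Adjoin a variable $c$, and extend $w$ to $K'=K(c)$ as the Gauss valuation with $w(c)=2np\epsilon$. Let $\OO_w$ be its valuation ring. Extend it further to $K'(x_1,\ldots,x_n)$ as the Gauss valuation with $w(x_i)=0$, and substitute $y_i=cx_i$. By \eqref{Taylor bound}, $\tau$ embeds $K$ in the completion of $K'(x)$, and $w(\tau f)=w(f)$.

The elements of $\tau(K)$ are separably algebraic over $k(\tau(t))\subset K'(x)$. For a valuation of rank one, the separable closure in the completion is the henselization. It follows that $\tau(K)$ lies in the fraction field of an integral \'etale $\OO_w[x]$-algebra $B$, and that the valuation ring of $w$ in this field is a local ring of $B$. Write $\eta_0=\gamma(\dlog t)^r$. After inverting an element of $B$ of value zero, we may assume
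\begin{equation}\label{finite conditions}
 \tau(\OO(Z))\subset B,\qquad u:=\frac{\tau(\gamma)}{\gamma}\prod_i(1+cx_i)^{-r}\in B^\times.
\end{equation}
Put $\delta=(\gamma c^{rn})^{-1}$. Then $w(\delta)\ge b-2rn^2p\epsilon>0$, so $\delta$ is a nonunit of $B$.

\smallskip
\noindent\textbf{Step 3.} The ring $\OO_w$ is the filtered union of its normal finitely generated $k$-subalgebras $A$ with fraction field $K'$. For $A$ large enough, $B$ descends to an \'etale $A[x]$-algebra $B_A\subset B$ which still satisfies \eqref{finite conditions}, and $\delta\in A$. Thus $Y=\Spec B_A$ is a normal variety over $k$, smooth over $\Spec A$, with a dominant morphism $\tau:Y\to Z$. The image of $\tau^*\eta_0$ in $(\Omega^n_{Y/A})^{\otimes r}$ is
\begin{equation}\label{relative pole}
 u\,\delta^{-1}(dx_1\wedge\cdots\wedge dx_n)^r.
\end{equation}
Let $G$ be a component of the zero locus of $\delta$ on $Y$. Then \eqref{relative pole} has a pole along $G$. By smoothness, $G$ lies over a prime divisor of $\Spec A$, whose uniformizer is also a uniformizer at $G$. Consequently, the relative logarithmic differential of every nonzero rational function on $Y$ is regular at $G$.

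The restriction of $\ord_G$ along $\tau$ is nonnegative on $\OO(Z)$. It is either trivial, or discrete with residue field of transcendence degree $n-1$. In the latter case it is a multiple of a divisorial valuation \cite[Lemma~2.45]{KM}. If the conclusion of the proposition were false, then in both cases we could write $\eta_0=g(\dlog f)^r$ with $\ord_G(\tau g)\ge0$. In the divisorial case, we take for $f$ a uniformizer and units lifting a separating basis of the residue field. The form \eqref{relative pole} would then be regular at $G$, a contradiction.
\end{proof}

\begin{corollary}\label{multiplicity one}
If $(X_0^\nu,\Delta_0)$ is log canonical, then $a(E)\ge0$ for every divisor $E$ over $\XX$ with $\ord_E(\pi)=1$.
\end{corollary}
\begin{proof}
If $a(E)<0$, the valuation in Proposition~\ref{specialization} satisfies the hypothesis of Proposition~\ref{real to divisorial}. The resulting divisor contradicts log canonicity.
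\end{proof}

\section{K-semistability in positive characteristic}\label{stability section}

We first define the local difference of two modular heights, which includes the Donaldson--Futaki invariant as a special case. We then show in Proposition~\ref{valuative inequality} that K-semistability gives a lower bound for the log discrepancy of every divisor.

\subsection{Local height differences}\label{local heights}

Let $(\XX,\LL)$ and $(\XX',\LL')$ be projective $\OO$-varieties with ample $\Q$-line bundles and the same polarized generic fiber, of degree $V$. Assume that $X_0$ is reduced and $K_{\XX/\OO}\sim_\Q\lambda\LL$. We use the forms $\eta$ of Section~\ref{notation} with $\Delta=0$.

On the normalized graph of $\XX'\dashrightarrow\XX$, write $\LL'=\LL+\Phi$ with $\Phi$ vertical. For the components $E_i$ of the special fiber of $\XX'$, put
\begin{equation*}
 \mu_i=\frac{\LL'^n\cdot E_i}{V},\qquad a_i=\frac1r\ord_{E_i}(\eta),\qquad\varphi_i=\ord_{E_i}(\Phi).
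\end{equation*}
If this fiber is reduced, then $\sum_i\mu_i=1$ and $a_i=a(E_i)$. Define
\begin{equation}\label{M definition}
 \begin{aligned}
 \EE&=\frac1{(n+1)V}\sum_{j=0}^n\Phi\cdot\LL'^j\cdot\LL^{n-j},\\
 M(\XX',\LL')&=\sum_i\mu_ia_i+\lambda\Bigl(\EE-\sum_i\mu_i\varphi_i\Bigr).
 \end{aligned}
\end{equation}
This is the local contribution to the difference of the heights \eqref{modular height}. Indeed, after division by $V$, the self-intersection changes by $(n+1)\EE$, and the canonical term changes by
\begin{equation*}
 \sum_i\mu_ia_i+\lambda\Bigl((n+1)\EE-\sum_i\mu_i\varphi_i\Bigr).
\end{equation*}

We recall two standard facts. By the local Hodge index theorem \cite[Section~2]{YZ}, the terms in the sum defining $\EE$ are nonincreasing in $j$. Hence
\begin{equation}\label{Hodge index}
 \EE\ge\sum_i\mu_i\varphi_i.
\end{equation}
Next, for $l$ sufficiently divisible, choose a basis $s_1,\ldots,s_N$ of $H^0(\XX,l\LL)$ such that the $\pi^{-e_j}s_j$ form a basis of $H^0(\XX',l\LL')$. The relative Hilbert--Samuel formula \cite{BE} says that
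\begin{equation}\label{Hilbert Samuel}
 \EE=\lim_{l\to\infty}\frac1{lN}\sum_je_j.
\end{equation}

For the rest of this section, let $Z$ be a normal projective variety of dimension $n$ over $k$, with an ample $\Q$-line bundle $H$ such that $K_Z\sim_\Q\lambda H$. A normal ample test configuration $(\TT,\HH)$ is a normal $\mathbb G_m$-equivariant polarized model of $(Z,H)\times\mathbb G_m$ over $\mathbb A^1$. We compare it with the product model over the completed local ring at the origin. By the formula of Odaka \cite{Od1} and Wang \cite{Wang}, its Donaldson--Futaki invariant is $M(\TT,\HH)$, up to a positive normalization; see also \cite[Section~3]{BHJ}. Thus $(Z,H)$ is K-semistable if and only if $M(\TT,\HH)\ge0$ for all such $(\TT,\HH)$.

\subsection{Higher derivations and vanishing orders}

For a separating transcendence basis $z$ of $k(Z)$, the operators $\partial^{[\alpha]}$ are the coefficients of the Taylor homomorphism $T:k(Z)\to k(Z)[[y]]$ with $T(z_i)=z_i+y_i$. We need the following form of Eisenstein's theorem.

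\begin{lemma}\label{Eisenstein}
For every divisorial valuation $w$ on $k(Z)$, there is $c$ such that
\begin{equation*}
 w(\partial^{[\alpha]}f)\ge w(f)-c|\alpha|\qquad\text{for all }f\text{ and }\alpha.
\end{equation*}
\end{lemma}
\begin{proof}
Choose \'etale coordinates $z'$ at the generic point of the divisor, with $z'_1$ a uniformizer. For these coordinates the assertion holds with $c=w(z_1')$, since $f$ is a unit times a power of $z'_1$. We have
\begin{equation*}
 T(f)=\sum_\beta(\partial_{z'}^{[\beta]}f)\,U^\beta,\qquad U_i=T(z_i')-z_i'.
\end{equation*}
It remains to bound the coefficients of $U_i$. As $z_i'$ is separable over $k(z)$, there is a polynomial relation $U_i=\sum q_{\alpha,j}y^\alpha U_i^j$ over $k(Z)$, in which $2|\alpha|+j\ge2$ for every term. Choose $g\ne0$ with $w(g)\ge0$ and $w(gq_{\alpha,j})\ge0$. After substituting $y=g^2y'$ and $U_i=gU'$, the relation has integral coefficients. Successive approximation shows that $U'$ has integral coefficients as a series in $y'$. Thus the coefficient of $y^\alpha$ in $U_i$ has value at least $-2w(g)|\alpha|$.
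\end{proof}

Replacing $H$ by a multiple and rescaling $\lambda$, we assume that $H$ is very ample and that $R=\bigoplus_lR_l$, with $R_l=H^0(Z,lH)$, is generated by $R_1$. Valuations are evaluated on sections by means of local trivializations.

Let $w=\ord_G$ for a prime divisor $G$ over $Z$, and let $A(w)$ be its log discrepancy. A flag at a general point of $G$, beginning with $G$, gives a valuation $\nu$ with values in $\Z^n$ whose first coordinate is $w$. Put $\Gamma_l=\nu(R_l\setminus0)$, and let $\Pi$ be the Okounkov body, the closure of $\bigcup_l\Gamma_l/l$. We use the following facts from \cite{KK}.
\begin{enumerate}[(1)]
\item We have $\#\Gamma_l=\dim R_l$ and $\vol\Pi=(H^n)/n!$.
\item For a compact subset $\Pi'$ of the interior of $\Pi$, the set $\Gamma_l$ contains $l\Pi'\cap\Z^n$ for all large $l$.
\item If the differences of a finite set $\Gamma$ generate $\Z^n$, its $j$-fold sumset $j\Gamma$ has cardinality asymptotic to $j^n$ times the volume of the convex hull of $\Gamma$.
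\end{enumerate}
The mean vanishing order of $w$ is
\begin{equation*}
 S(w)=\frac1{\vol\Pi}\int_\Pi x_1\,dx.
\end{equation*}

The next lemma is due to Blum--Jonsson \cite{BJ}. We recall the argument to show that the characteristic plays no role.

\begin{lemma}\label{basis type}
Given $\epsilon>0$, the following holds for all large $l$. For every basis $s_1,\ldots,s_N$ of $R_l$ and every divisorial valuation $w$,
\begin{equation*}
 \frac1{lN}\sum_jw(s_j)\le(1+\epsilon)S(w).
\end{equation*}
\end{lemma}
\begin{proof}
Here we fix one flag, independent of $w$, and use its sets $\Gamma_l$ and body $\Pi$. The concave transform of Boucksom--Chen \cite{BC} is a nonnegative concave function $G_w$ on $\Pi$, of mean $S(w)$, with $w(s)\le lG_w(\nu(s)/l)$ for $s\in R_l\setminus0$. The sum of the $w(s_j)$ is largest for a basis adapted to $w$, and such a basis can also be adapted to $\nu$. The sum is thus at most $l\sum_{\gamma\in\Gamma_l}G_w(\gamma/l)$. Nonnegative concave functions of mean one are bounded by $n+1$, and are uniformly Lipschitz on compact subsets of the interior. Their Riemann sums therefore converge uniformly.
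\end{proof}

\subsection{The valuative inequality}

\begin{proposition}\label{valuative inequality}
Suppose that $(Z,H)$ is K-semistable. For every $w=\ord_G$ and every rational $\theta>0$,
\begin{equation}\label{truncated inequality}
 \int_{\Pi\cap\{x_1\le\theta\}}\bigl(A(w)+\lambda x_1\bigr)\,dx\ge0.
\end{equation}
In particular, $Z$ is log canonical and $A(w)+\lambda S(w)\ge0$.
\end{proposition}
\begin{proof}
Put $\Pi^-=\Pi\cap\{x_1\le\theta\}$ and $\Pi^+=\Pi\cap\{x_1>\theta\}$, and let $\mu^\pm=\vol\Pi^\pm/\vol\Pi$. Since $H$ is globally generated, $\Pi$ meets $\{x_1=0\}$, and so $\mu^->0$. The last assertions follow from \eqref{truncated inequality} by taking $\theta$ small or large.

We construct test configurations which approximate the filtration $\min\{w(s),\theta\deg s\}$. Fix $\epsilon>0$ smaller than the nonzero numbers among $\mu^\pm$. Below, $C$ and the implied constants are independent of $\epsilon$ and of the test configuration.

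\smallskip
\noindent\textbf{Step 1.} Cover the smooth locus of $Z$ by finitely many affine charts $Z_h=\{h\ne0\}$, with $h\in R$ homogeneous. We require each chart to have \'etale coordinates $z$ and a nowhere vanishing section $s_0\in R_1$. For $s\in R_l$, put
\begin{equation*}
 D_\alpha s=h^{\beta|\alpha|}s_0^l\,\partial^{[\alpha]}(s/s_0^l).
\end{equation*}
Apply Lemma~\ref{Eisenstein} to the components of $\divi h$ and to $w$. As $Z$ is normal, we can choose positive integers $\beta,c$, the same for all charts, such that
\begin{equation*}
 D_\alpha s\in R,\qquad w(D_\alpha s)\ge w(s)-c|\alpha|.
\end{equation*}
Let $t$ be the coordinate on $\mathbb A^1$. For each chart, $\tau=\sum_\alpha t^{c|\alpha|}D_\alpha\,y^\alpha$ is a ring homomorphism from $R[t^{\pm1}]$ to $R[t^{\pm1}][[y]]$ which fixes $t$.

Write $\Gamma_l^\pm=\Gamma_l\cap l\Pi^\pm$. By the facts recalled above, we can choose $l$ with $\theta l\in\Z$ such that
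\begin{equation}\label{sumsets}
 \#(j\Gamma_l^\pm)\ge(\mu^\pm-\epsilon)\dim R_{jl}\qquad\text{for all large }j.
\end{equation}
For $\gamma\in\Gamma_l$, choose $s_\gamma\in R_l$ with $\nu(s_\gamma)=\gamma$, and put
\begin{equation*}
 \tilde s_\gamma=t^{-\min\{\gamma_1,\theta l\}}s_\gamma.
\end{equation*}
Let $\RR$ be generated over $R[t]$ by the $\tilde s_\gamma$ and their images under all compositions of the operators $t^{c|\alpha|}D_\alpha$ from all charts. All but finitely many of these images lie in $R[t]$. Hence $\RR$ is finitely generated, and $\tau(\RR)\subset\RR[[y]]$. Each generator has the form
\begin{equation}\label{generator bound}
 t^{-e}s,\qquad e\le\min\{w(s),\theta\deg s\}.
\end{equation}

Let $\widetilde\RR$ be the normalization of $\RR[t^{1/b}]$, and put $(\TT,\HH)=(\Proj\widetilde\RR,\OO(1))$. This is a normal ample test configuration with parameter $t^{1/b}$. The components of a central fiber are $\mathbb G_m$-invariant, so their valuations are Gauss extensions of valuations on $k(Z)$ \cite[Section~4]{BHJ}. We may therefore choose $b$ so divisible that the central fiber is reduced. Since $\widetilde\RR[[y]]$ is normal, we also have
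\begin{equation}\label{stable normalization}
 \tau(\widetilde\RR)\subset\widetilde\RR[[y]];
\end{equation}
this is Seidenberg's argument \cite{Sei}.

Normalize the valuation $v_i$ of the component $E_i$ by $v_i(t)=1$, and let $w_i$ be its restriction to $k(Z)$. Accordingly, divide $a_i,\varphi_i,\EE$ and $M$ by $b$. The order of a homogeneous element along $E_i$, as a section of a multiple of $\HH$, is
\begin{equation*}
 \chi_i(t^es)=e+w_i(s)+\varphi_i\deg s.
\end{equation*}
It is nonnegative on $R_1$ and zero on some generator of positive degree. By \eqref{generator bound}, we obtain $0\le\varphi_i\le\theta$. The filtration of $R$ defined by the test configuration is $\chi=\min_i\chi_i\ge0$.

\smallskip
\noindent\textbf{Step 2.} Consider the two Gauss valuations defined by
\begin{equation*}
 \psi^-(t^es)=e+w(s),\qquad\psi^+(t^es)=e+\theta\deg s.
\end{equation*}
They are nonnegative on $\widetilde\RR$ by \eqref{generator bound}. In particular,
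\begin{equation}\label{filtration bound}
 \chi(s)\le\min\{w(s),\theta\deg s\}.
\end{equation}
For each element of $j\Gamma_l^\pm$, choose a corresponding product of $j$ elements $\tilde s_\gamma$ with $\gamma\in\Gamma_l^\pm$. These products have $\psi^\pm$-value zero. Since the underlying sections have distinct values under $\nu$, the products are linearly independent modulo the prime ideal $\{\psi^\pm>0\}$.

If $\mu^\pm>0$, it follows from \eqref{sumsets} that this ideal defines a component $E_i$ with $\mu_i\ge\mu^\pm-\epsilon$. By normality, $\chi_i=\psi^\pm$. For the sign $-$, we have $w_i=w$, $\varphi_i=0$ and $a_i=A(w)$. For the sign $+$, the valuation $w_i$ is trivial, $\varphi_i=\theta$ and $a_i=0$. Let $I$ index all the other components. Then
\begin{equation}\label{small mass}
 \sum_{i\in I}\mu_i\le2\epsilon,\qquad\sum_i\mu_i\varphi_i=\mu^+\theta+O(\epsilon).
\end{equation}
The sections underlying the chosen products have equality in \eqref{filtration bound}, and they account for all but a proportion $2\epsilon$ of $\Gamma_{jl}$. Formula~\eqref{Hilbert Samuel} gives
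\begin{equation*}
 \EE=\frac1{\vol\Pi}\int_\Pi\min\{x_1,\theta\}\,dx+O(\epsilon).
\end{equation*}
Substituting in \eqref{M definition}, we find
\begin{equation}\label{M approximation}
 0\le M=\frac1{\vol\Pi}\int_{\Pi^-}\bigl(A(w)+\lambda x_1\bigr)\,dx+\sum_{i\in I}\mu_ia_i+O(\epsilon).
\end{equation}
It remains to bound the sum over $I$ from above.

\smallskip
\noindent\textbf{Step 3.} Fix a chart $Z_h$. By \eqref{stable normalization}, the coefficients of $\tau$ of order one are derivations of $\widetilde\RR$. On the function field of $\TT$, they act as $t^ch^\beta\,\partial/\partial z_j$. Thus every $f$ regular at the generic point of $E_i$ satisfies
\begin{equation*}
 v_i(\partial f/\partial z_j)\ge-c-\beta\chi_i(h).
\end{equation*}
We apply this to relative \'etale coordinates $f_1,\ldots,f_n$ at that point and take the Jacobian determinant. This gives
\begin{equation*}
 a_i\le\frac1r\,w_i\bigl(\eta/(dz_1\wedge\cdots\wedge dz_n)^r\bigr)+n\bigl(c+\beta\chi_i(h)\bigr).
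\end{equation*}
The quotient on the right is a local equation of a fixed Cartier divisor supported in $\{h=0\}$. Since $\varphi_i\le\theta$, we get $a_i\le C(1+w_i(h))$ for every chart.

The common zeros of the sections $h$ form the singular locus, which has codimension at least two. Choose nonzero homogeneous elements $g_1,g_2$ of the ideal they generate, whose divisors have no common component. Then
\begin{equation}\label{discrepancy bound}
 a_i\le C(1+u_i),\qquad u_i=\min\{w_i(g_1),w_i(g_2)\}.
\end{equation}

\smallskip
\noindent\textbf{Step 4.} We claim that, for $\Lambda>0$,
\begin{equation}\label{tail bound}
 \sum_{u_i\ge\Lambda}\mu_i\le C\Lambda^{-2}.
\end{equation}
For $n=1$, all $u_i$ are zero. Let $n\ge2$, take $m$ large and divisible, and put $q=\lfloor m\theta/\Lambda\rfloor+1$ and $J=(g_1^q,g_2^q)\cap R_m$. Filtering by the monomials in $g_1,g_2$ gives
\begin{equation*}
 \dim R_m/J\le q^2\max_{m'\le m}\dim\bigl(R/(g_1,g_2)\bigr)_{m'}\le Cq^2m^{n-2}.
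\end{equation*}
Restrict the sections of $m\HH$ to the union of the $E_i$ with $u_i\ge\Lambda$. This restriction factors through the graded space of $R_m$ for the filtration $\chi$, whose jumps lie in $[0,m\theta]$. On $J$, each of the relevant $\chi_i$ exceeds $m\theta$. The restriction therefore kills the graded space of $J$, and its image has dimension at most $\dim R_m/J$. By ampleness, the dimension of the image is asymptotic to $(H^n)\,m^n\sum_{u_i\ge\Lambda}\mu_i/n!$. Letting $m\to\infty$ proves \eqref{tail bound}.

Equations~\eqref{small mass}, \eqref{discrepancy bound} and \eqref{tail bound} now give
\begin{equation*}
 \sum_{i\in I}\mu_ia_i\le C\epsilon+C\int_0^\infty\min\{2\epsilon,C\Lambda^{-2}\}\,d\Lambda=O(\sqrt\epsilon).
\end{equation*}
We let $\epsilon\to0$ in \eqref{M approximation} and obtain \eqref{truncated inequality}.
\end{proof}

\section{Comparison of integral models}\label{comparison section}

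Proposition~\ref{valuative inequality} bounds log discrepancies on a K-semistable fiber, and Corollary~\ref{multiplicity one} transfers these bounds to the components of any other model. This gives the local height inequality, from which the global one follows by summation.

\subsection{The local inequality}

\begin{proposition}\label{local inequality}
Let $(\XX,\LL)$ and $(\XX',\LL')$ be as in Section~\ref{local heights}. If $X_0$ is normal and $(X_0,\LL|_{X_0})$ is K-semistable, then $M(\XX',\LL')\ge0$.
\end{proposition}
\begin{proof}
Choose an extension of $\OO$, of degree $e$, for which the normalized base change of $\XX'$ has reduced special fiber. It multiplies $\EE$ and $\sum_i\mu_i\varphi_i$ by $e$. By Lemma~\ref{base change}, the new value of $\sum_i\mu_ia_i$ is at most $e$ times the old one. We may therefore assume that the special fiber of $\XX'$ is reduced.

Since $X_0$ is normal, $\XX$ is smooth at the codimension one points of $X_0$. The different of the zero boundary is thus zero, and $K_{X_0}\sim_\Q\lambda\LL|_{X_0}$. Proposition~\ref{valuative inequality} shows that $X_0$ is log canonical, and Corollary~\ref{multiplicity one} gives $a_i\ge0$. For $\lambda\ge0$, the result follows from \eqref{Hodge index}.

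Suppose that $\lambda<0$, and fix $\epsilon>0$. Take $l$ large and divisible, and let $s_j,e_j$ be as in \eqref{Hilbert Samuel}. Put
\begin{equation*}
 \Delta=\frac{|\lambda|}{1+\epsilon}\cdot\frac1{lN}\sum_{j=1}^N\divi(s_j).
\end{equation*}
The $s_j$ reduce to a basis of $H^0(X_0,l\LL)$. Hence $\Delta$ is an effective $\Q$-Cartier divisor which does not contain $X_0$. For every divisorial valuation $w$ on $X_0$, Lemma~\ref{basis type} and Proposition~\ref{valuative inequality} give
\begin{equation*}
 w(\Delta|_{X_0})\le|\lambda|S(w)\le A(w).
\end{equation*}
Thus $(X_0,\Delta|_{X_0})$ is log canonical. Corollary~\ref{multiplicity one}, applied with this boundary, gives $a_i\ge\ord_{E_i}(\Delta)$.

On the other hand, $\pi^{-e_j}s_j$ is a section of $l\LL'$, so $\ord_{E_i}(s_j)\ge e_j-l\varphi_i$. Therefore
\begin{equation*}
 a_i\ge\frac{|\lambda|}{1+\epsilon}\Bigl(\frac1{lN}\sum_je_j-\varphi_i\Bigr).
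\end{equation*}
Letting $l\to\infty$ and then $\epsilon\to0$, we obtain $a_i+\lambda(\EE-\varphi_i)\ge0$ for every $i$. The average of these numbers with weights $\mu_i$ is $M(\XX',\LL')$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{height theorem}]
Let $(\XX',\LL')$ be defined over $F'$. The fibers of $\XX$ are geometrically normal, so $\XX_{\OO_{F'}}$ is normal and globally K-semistable. Its relative canonical divisor is the pullback of that of $\XX$, and it has the same height.

For a prime $\mathfrak P$ of $F'$, let $M_{\mathfrak P}$ be the quantity \eqref{M definition} for the two models over the completed strict henselization at $\mathfrak P$. It is zero for all but finitely many $\mathfrak P$. The archimedean terms of the two heights agree, so
\begin{equation}\label{global difference}
 h_K(\XX',\LL',h)-h_K(\XX,\LL,h)=\frac1{[F':\Q]}\sum_{\mathfrak P}M_{\mathfrak P}\log N\mathfrak P.
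\end{equation}
Every term is nonnegative by Proposition~\ref{local inequality}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{adjunction theorem}]
The hypotheses are preserved by finite extensions of $\OO$, so it suffices to prove the first assertion. Suppose that $a(E)<0$ for a divisor $E$ on a normal proper birational model of $\XX$, whose image meets $X_0$.

We first reduce to the case where $E$ is vertical. If $E$ is horizontal, it meets the special fiber of its model. Localize at a generic point of this intersection, which gives an excellent normal scheme of dimension two. By \cite{Lip} and further blowing up, we may assume that this scheme is regular and that $E$, the special fiber and the divisor of $\eta$ have simple normal crossings. Then $E$ meets a vertical divisor $G$. Blow up their intersection, and continue by blowing up the intersection of $E$ with the last exceptional divisor. The $j$-th exceptional divisor is vertical and has log discrepancy $a(G)+ja(E)$, which is negative for large $j$.

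For vertical $E$, Lemma~\ref{base change} gives, after a finite extension of $\OO$, a vertical divisor of multiplicity one with negative log discrepancy. This contradicts Corollary~\ref{multiplicity one}.
\end{proof}

\begin{remark}
For $\lambda\ge0$, the proof of Proposition~\ref{local inequality} needs only that $X_0$ is reduced and that $(X_0^\nu,\Delta_0)$ is log canonical for $\Delta=0$. In the Calabi--Yau and canonically polarized cases, Theorem~\ref{height theorem} therefore also holds for models with $K_{\XX/\OO_F}\sim_\Q\lambda\LL$ and semi-log canonical geometric fibers. Moreover, Proposition~\ref{local inequality} allows $\OO=k[[\pi]]$. It thus gives the corresponding minimization of the CM degree for families over curves in characteristic $p$.
\end{remark}

\end{document}
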